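# Long-range correlations in boundary driven conservative spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the two-point function in the non-equilibrium steady state of Ginzburg–Landau processes of gradient type with nonlinear diffusivity. In every dimension, and for arbitrary reservoir densities, $N^d$ times the covariance of two spins at macroscopic distance converges to the kernel predicted by fluctuating hydrodynamics. The single-site potential need not be convex. As an application we show that the stationary density fluctuations are Gaussian.

## 1. Introduction and main result

Let $V=\varphi+\psi$ be a smooth function on $\mathbb R$ such that $\inf\varphi''>0$, and such that $\varphi''$ and $\psi$ are bounded together with all their derivatives. For $\rho\in\mathbb R$ let $\mu_\rho$ be the probability measure of mean $\rho$ proportional to $e^{-V(u)+\lambda(\rho)u}du$. We denote its variance by $\sigma^2(\rho)$ and write $\tilde f(\rho)=\mu_\rho(f)$.

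Let $h$ be a smooth function all of whose derivatives of positive order are bounded. The *mobility* $a(u,v)$ is the bounded solution of
$$(V'(u)-V'(v))\,a-(\partial_u-\partial_v)a=h(u)-h(v).\tag{1.1}$$
We assume
$$\inf a>0,\qquad \liminf_{|u|\to\infty}h(u)/u>0 .\tag{1.2}$$
This holds whenever $\inf h'>0$ (see Section 2.1). It also holds for $h=V'$, in which case $a=1$.

Fix $d\ge1$ and $\rho_-,\rho_+\in\mathbb R$. The spins $\eta_x\in\mathbb R$ live on $\Lambda=\{1,\dots,N-1\}\times(\mathbb Z/N\mathbb Z)^{d-1}$. The sites with $x_1=0$ and $x_1=N$ are reservoirs, of densities $\rho_-$ and $\rho_+$. A bond $b=(x,x+e_i)$ has at least one end in $\Lambda$. We set
$$\nabla_bG=G_{x+e_i}-G_x,\qquad\partial_b=\partial_{x+e_i}-\partial_x,$$
where $\partial_x=\partial/\partial\eta_x$ in $\Lambda$ and $\partial_x=0$ at the reservoirs. Inside $\Lambda$ let $a_b=a(\eta_x,\eta_{x+e_i})$. If $b$ joins $x$ to a reservoir site $z$, let $a_b=\int a(\eta_x,v)\mu_{\rho_\pm}(dv)$ and read $h(\eta_z)$ as $\tilde h(\rho_\pm)$. The Ginzburg–Landau process has generator
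$$L=\sum_b\big(a_b\,\partial_b^2-\nabla_bh(\eta)\,\partial_b\big).\tag{1.3}$$
By (1.1) each inner bond is reversible for all the homogeneous products of $\mu_\rho$, and each reservoir bond is reversible for $\mu_{\rho_\pm}$. The process has a unique invariant measure $\pi=\pi_N$, the *steady state*. For $\rho_-\ne\rho_+$ it is in general not explicit.

Put $D=\tilde h'$ and $\chi=D\sigma^2$. On $\Omega=(0,1)\times(\mathbb R/\mathbb Z)^{d-1}$ the stationary profile $\bar\rho$ is defined by
$$\tilde h(\bar\rho(u))=(1-u_1)\tilde h(\rho_-)+u_1\tilde h(\rho_+).$$
Let $\mathsf p_t(z,u)$ be the transition density of the diffusion with generator $D(\bar\rho)\Delta$, killed on $\partial\Omega$, and set
$$\mathcal C(u,v)=\int_0^\infty\!\!\int_\Omega\Delta[\chi(\bar\rho)](z)\;\mathsf p_t(z,u)\,\mathsf p_t(z,v)\,dz\,dt .\tag{1.4}$$

**Theorem 1.1.** *Let $f_1,f_2$ be Lipschitz functions, let $u\neq v$ be points of $\Omega$, and let $x_N/N\to u$, $y_N/N\to v$. Then*
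$$\lim_{N\to\infty}N^d\,\mathrm{Cov}_{\pi_N}\big(f_1(\eta_{x_N}),f_2(\eta_{y_N})\big)=\tilde f_1'(\bar\rho(u))\,\tilde f_2'(\bar\rho(v))\;\mathcal C(u,v).$$

With $\mathcal C$ replaced by its lattice version (5.6), the proof gives a polynomial rate. In Section 6 we deduce a central limit theorem for the density field under $\pi_N$.

Suppose $\rho_-\neq\rho_+$. If $\chi$ is a strictly convex or strictly concave function of $\tilde h$ between the reservoir densities, then $\mathcal C$ has a strict sign. For example, take $V=u^2/2$ and $h=u+\frac12\sin u$. Distant spins are negatively correlated when $\rho_\pm\in[-\frac\pi2,\frac\pi2]$, and positively correlated when $\rho_\pm\in[\frac{2\pi}3,\frac{4\pi}3]$.

Long-range correlations are a basic prediction for systems carrying a steady current [KCD, S, BDGJL]. Spohn [S] derived (1.4) from fluctuating hydrodynamics and proved it for symmetric simple exclusion. The profile is known for wide classes of models [ELS]. As far as we know, correlations and stationary fluctuations of boundary driven conservative systems have been obtained only when the correlations obey closed equations [S, LMO, GKR] or the steady state is a product measure [GNR].

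The nearest results for nonlinear models concern the torus. Chang and Yau [CY] proved a dynamical central limit theorem for Ginzburg–Landau processes in $d=1$. The relative entropy method of Jara and Menezes [JM] reaches $d\le3$. It has been applied to gradient exclusion processes [LS] and to the steady state of a reaction–diffusion model with a small parameter [GJMM]. Its global entropy bound, of order $N^{d-2}$ for $d\geq3$, does not see a single covariance of order $N^{-d}$.

We work instead with marginals on boxes of size $N^\varepsilon$. The main input is Caputo's uniform Poincaré inequality [C, Theorem 1.1], proved in answer to a question of Varadhan [V]. Let $B$ be a rectangle with sides at most $2\ell$, and let $\nu$ be a homogeneous product measure on $\mathbb R^B$ conditioned on any value of $\sum\eta_x$. Then
$$\mathrm{Var}_\nu(F)\le C\sum_{x\in B}\nu[(\partial_xF)^2],\qquad \mathrm{Var}_\nu(F)\le C\ell^2\sum_{b\subset B}\nu[(\partial_bF)^2].\tag{1.5}$$
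From (1.5) we deduce that the local marginals of a solution of the forward equation are controlled by its moments of bounded degree in smooth averages of the spins, up to an arbitrarily high power of $1/N$ (Theorem 4.1). This closes a finite hierarchy for the response of the steady state to a local perturbation of the noise.

Several devices are borrowed. The weighted entropy of nested marginals goes back to Fritz [F], and a Caccioppoli inequality for particle systems appears in [GGM]. Playing such an inequality against a Poincaré inequality on small blocks, and the trace argument in Lemma 4.2, come from the theory of harmonic functions of polynomial growth [CM, K]. Lemma 2.3 is in the spirit of [JM], and Lemma 3.3 in that of [GOVW]. Bounding covariances through the sensitivity to the noise is familiar from homogenization [GO]. The notation $\prec$ is adapted from [EKY].

Three comments on the scope of the result are in order.

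1. The gradient condition (1.1) is essential to the proof. We do not treat general non-gradient mobilities.
2. The potentials of [C] may grow faster than quadratically. We need $V''$ and $h'$ bounded, for Lemma 3.1 and for the finite speed of propagation.
3. Neither $\psi$ nor $\rho_+-\rho_-$ is assumed small, and no monotonicity of the process is used.

Section 2 collects some tools. Section 3 compares $\pi$ locally with a product measure, and Section 4 studies the process restricted to a few boxes. Theorem 1.1 is proved in Section 5, and Section 6 treats the fluctuation field.

## 2. Basic tools

Throughout, $N$ is large, scales are rounded to integers, and distances are in the maximum norm. We fix
$$\varepsilon=\frac1{20(d+4)},\qquad R_0=N^{\varepsilon},\qquad\tau=N^{6\varepsilon},\qquad R_*=N^{7\varepsilon}.$$
A quantity is *negligible* if it is $O(N^{-\beta})$ for every $\beta$.

For $X\subset\Lambda$, $X^n$ is the set of sites of $\Lambda$ within distance $n$ of $X$. A bond is *in* $U\subset\Lambda$ if those of its ends which lie in $\Lambda$ belong to $U$. A *tiling of mesh $\ell$* is a product partition into rectangles, called blocks, with sides between $\ell$ and $2\ell$. Test functions vanish at the reservoirs.

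An *$R$-weight* centred at $x$ is a function $\omega$ on the sites of $\{x\}^R$, or on the bonds in it, with $|\omega|\le R^{-d/2}$. An *$R$-bump* is an $R$-weight $\theta$ on sites with $|\Delta\theta|\le R^{-d/2-2}$, where $\Delta$ is the lattice Laplacian.

Let $\rho_x=\bar\rho(x/N)$, $\lambda_x=\lambda(\rho_x)$ and $\mu=\bigotimes_x\mu_{\rho_x}$. Let $\chi_b$ be the average of $\chi(\rho_x)$ over the two ends of $b$. For Lipschitz $f$ put
$$w^f_x=f(\eta_x)-\tilde f(\rho_x)-\tilde f'(\rho_x)(\eta_x-\rho_x),\qquad w=w^h,$$
$$Y(G)=\sum_xG_x(\eta_x-\rho_x),\qquad w^f(G)=\sum_xG_xw^f_x,\qquad\hat a(G)=\sum_bG_b(a_b-\chi_b).$$

By the Bakry–Émery and Holley–Stroock criteria, products of the measures $\mu_\rho$ satisfy a uniform logarithmic Sobolev inequality. Lipschitz functions are therefore sub-Gaussian under them. We write $H(\cdot|\cdot)$ for relative entropy and use freely the entropy inequality $Q(Z)\le H(Q|\mu)+\log\mu(e^Z)$.

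### 2.1. One-site estimates

Write $\partial^*\phi=-\phi'+(V'-\lambda(\rho))\phi$ for the adjoint of the derivative in $L^2(\mu_\rho)$.

**Lemma 2.1.** *Let $\rho$ lie between $\rho_-$ and $\rho_+$, and let $f$ be Lipschitz with $\mu_\rho(f)=0$. The equation $\partial^*\phi=f$ has a solution with $|\phi|+|\phi'|\le C\|f'\|_\infty$ and $\mu_\rho(\phi)=\mu_\rho(uf)$. The solution $\zeta$ for $f(u)=u-\rho$ satisfies $\zeta\ge c>0$.*

*Proof.* With $\mathsf V=V-\lambda(\rho)u$, take
$$\phi(u)=\int_0^\infty f(u+t)\,e^{\mathsf V(u)-\mathsf V(u+t)}dt .$$
For $u\ge\rho$ and $u'=u-\rho$ we have
$$c(u't+t^2)-C\le\mathsf V(u+t)-\mathsf V(u)\le C(1+u'+t)t,\qquad|\mathsf V'(u+t)-\mathsf V'(u)|\le Ct.$$
The bounds follow for $u\geq\rho$. For $u\le\rho$ use $\mu_\rho(f)=0$ to integrate over the other half-line. The last identity is an integration by parts. ∎

The same formula solves (1.1) in the variable $s=(u-v)/2$. One uses the even potential $V(m+s)+V(m-s)$ and the odd function $h(m+s)-h(m-s)$, where $m=(u+v)/2$. The estimates are uniform in $m$. They show that $a$ is symmetric, is bounded together with its derivatives, and is bounded below if $\inf h'>0$.

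Multiplying (1.1) by $u$ and integrating gives $\mu_\rho^{\otimes2}(a)=\chi(\rho)$. Hence $D\ge c$ on $\mathbb R$, and $\mu(a_b)=\chi_b+O(1/N)$.

### 2.2. The linearized equation

For $t\ge1$ let $\mathfrak p_t(x)=t^{-d/2}(1+|x|/\sqrt t)^{-d-3}$. On $\Lambda$ one has $\sum_x\mathfrak p_t(x)\le C$ and $\mathfrak p_s*\mathfrak p_t\le C\mathfrak p_{s+t}$. Given $\theta$, let $G_t$ solve
$$\partial_tG=D(\rho_x)\Delta G,\qquad G_0=\theta.$$
The energy identity gives
$$\int_0^\infty\sum_b(\nabla_bG_t)^2dt\le C\|\theta\|_2^2.\tag{2.1}$$

**Lemma 2.2.** *If $\theta$ is an $R$-bump centred at $x$, with $1\le R\le N$, and $\bar t=R^2+t$, then at every site $y$*
$$|G_t|+\bar t^{1/2}|\nabla G_t|+\bar t\,|\Delta G_t|\le CR^{d/2}\,\bar t^{-d/2}e^{-c|y-x|/\sqrt{\bar t}}\,e^{-ct/N^2}.$$
*In particular the left side is at most $CR^{d/2}\mathfrak p_{\bar t}(y-x)e^{-ct/N^2}$.*

*Proof.* The operator $D\Delta$ is self-adjoint in $\ell^2(1/D)$, with the Dirichlet form of simple random walk and with spectral gap at least $cN^{-2}$. For $\theta=1_x$ the bound on $G_t$ is the usual consequence of Nash's inequality and Davies' method [CKS]. The conjugated semigroups in that method are uniformly analytic, which gives the bound on $\partial_tG=D\Delta G$.

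For general $\theta$, sum these bounds against $\theta$. When $t\le R^2$, obtain $D\Delta G_t$ by evolving $D\Delta\theta$ instead. Finally, extend $G_t$ by odd reflection at the reservoirs and use
$$|\nabla G|\le C\big(k^{-1}\sup|G|+k\sup|\Delta G|\big)$$
on a ball of radius $k=\min(\sqrt{\bar t},N)$. ∎

We often *cut* a function bounded by $CR^{d/2}\mathfrak p_{\bar t}(\cdot-x)$, with $\bar t\geq R^2$. This means writing it as a sum, over the points $y$ of a grid of mesh of order $R$, of $CR^d\mathfrak p_{\bar t}(y-x)$ times an $R$-weight centred at $y$. The coefficients have bounded sum.

Let $P$ be the law of the stationary process on the whole time axis. It is realized as a strong solution with noise $\sqrt{2a_b}\,dB_b$ on the bond $b$, and $\mathcal F_r$ is its filtration. Since $\Delta\tilde h(\rho_x)=0$, we have $LY(G)=Y(D\Delta G)+w(\Delta G)$. Thus, for $s_0<s$,
$$Y(\theta)(\eta(s))=Y(G_{s-s_0})(\eta(s_0))+\sum_b\int_{s_0}^s\!\sqrt{2a_b}\,\nabla_bG_{s-r}\,dB_b+\int_{s_0}^s\! w(\Delta G_{s-r})(\eta(r))\,dr.\tag{2.2}$$

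### 2.3. A replacement lemma

**Lemma 2.3.** *Let $\omega$ be a function on $U=\{x\}^R$ with $\|\omega\|_2\le C$. There are functions $\xi_b,q$ on $\mathbb R^U$ such that, for smooth $F$,*
$$\mu(F\,w^f(\omega))=\sum_{b\subset U}\mu(\xi_b\,\partial_bF)+\mu(F q),\qquad\sum_b\xi_b^2\le CR^{3/2}.$$
*For every $R$-weight $\omega'$ and every $p<\infty$, the $L^p(\mu)$ norms of $q$ and of $\sum_b\xi_b\nabla_b\omega'$ are at most $C_pR^{-1/4}$. If $\omega$ is an $R$-weight, then every probability measure $Q$ on $\mathbb R^U$ satisfies*
$$Q|q|\le CR^{-d/2}H(Q|\mu)+CR^{-1/4}.$$
*The same holds for any other profile with values between $\rho_-$ and $\rho_+$.*

*Proof.* By Lemma 2.1, $w^f_y=\partial_y^*\phi_y$, where $\phi_y$ is bounded, centred and has bounded derivative. Tile $U$ with mesh $l=R^{3/4}$, and put $\bar\partial_B=|B|^{-1}\sum_{y\in B}\partial_y$. By the Poincaré inequality for functions on a rectangle,
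$$\sum_y\omega_y\phi_y\partial_y=\sum_b\xi_b\partial_b+\sum_B\Big(\sum_{y\in B}\omega_y\phi_y\Big)\bar\partial_B,\qquad\sum_b\xi_b^2\le Cl^2 .$$
The identity therefore holds with $q=\sum_Bq_B$, where
$$q_B=\frac1{|B|}\sum_{y\in B}(V'(\eta_y)-\lambda_y)\sum_{y\in B}\omega_y\phi_y-\frac1{|B|}\sum_{y\in B}\omega_y\phi_y' .$$
The $q_B$ are independent and centred, and $\|q_B\|_p\le C_pl^{-d/2}\|\omega1_B\|_2$. Hence $\|q\|_p\le C_pl^{-d/2}$.

Next, $\sum_b\xi_b\nabla_b\omega'=\sum_y\omega_y\phi_y(\omega'_y-\bar\omega'_B)$, where $\bar\omega'_B$ is the mean of $\omega'$ on the block of $y$. This sum has norm $O(R^{-d/2})$.

If $\omega$ is an $R$-weight, then $\mu(\exp(cR^{d/2}|q_B|))\le2$. The entropy inequality gives $Q|q|\le CR^{-d/2}(H(Q|\mu)+(R/l)^d)$. ∎

## 3. A priori bounds on the steady state

Let
$$\mathcal M=\sum_x(\eta_x-\rho_x)\,[(-\Delta)^{-1}(\eta-\rho)]_x.$$
If $c_b\le1$ denotes the effective resistance of $b$ with the reservoirs grounded, then
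$$L\mathcal M=-2\sum_x(\eta_x-\rho_x)(h(\eta_x)-\tilde h(\rho_x))+2\sum_bc_ba_b.\tag{3.1}$$
By (1.2), $\mathcal M$ is a Lyapunov function. For fixed $N$ the diffusion is uniformly elliptic. So $\pi$ exists, is unique, and has finite second moments and finite entropy [BKRS, Chapter 3].

### 3.1. Entropy of marginals

Let $Q$ have a bounded density with respect to $P$, and put $\mathsf e=H(Q|P)$. By Girsanov's theorem, under $Q$ the $B_b$ acquire drifts $v_b$ with $\int Q|v|^2dr\le2\mathsf e$.

Let $F$ be the density with respect to $\mu$ of the law of $\eta(r)$ under $Q$. Let $F_U$ be its marginal on $U$, and set
$$H_U=Q(\log F_U),\qquad I_U=\sum_{b\text{ in }U}Q[(\partial_b\log F_U)^2].$$
With adjoints taken in $L^2(\mu)$, (1.1) gives $L=-\sum_b(\partial_b^*+\nabla_b\lambda)a_b\partial_b$. Hence
$$\frac{d}{dr}H_U=\sum_bQ\big[(u_b-a_b\partial_b\log F)\,\partial_b\log F_U\big],\qquad u_b=\sqrt{2a_b}\,v_b-a_b\nabla_b\lambda.\tag{3.2}$$
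This differentiation is legitimate. Indeed $F$ has locally integrable Fisher information [BKRS, Section 7.4]. Its marginals therefore solve continuity equations with square integrable velocities, and the chain rule for the entropy applies [AGS, Section 10.1].

Take $U=\Lambda$. We have $|\nabla\lambda|\le C/N$, and $H_\Lambda\le CN^2I_\Lambda$ by the logarithmic Sobolev inequality for $\mu$. Since $H_\Lambda$ is bounded in $r$, we may integrate from $-\infty$ and obtain
$$H_\Lambda(r)+\int_{r-N^2}^rI_\Lambda\le C(N^d+\mathsf e).\tag{3.3}$$
Thus $Q|\eta(r)|^2\le C(N^d+\mathsf e)$. Conditioning on $\{|\eta(0)|>t\}$ now gives $\||\eta|\|_{L^p(\pi)}\le C_pN^{d/2}$.

We write $Z\prec z$ if $\|Z\|_{L^p(P)}\le C_{p,\kappa}N^\kappa z$ for all $p<\infty$ and $\kappa>0$, uniformly in centres, weights and times. Call $Q$ *tame* if $dQ/dP\le N^\beta$ for some fixed $\beta$. In that case $\mathsf e\le\beta\log N$.

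Suppose $Z\prec N^C$ and $z\geq N^{-C}$. Then $Z\prec z$ holds if and only if $|Q(Z)|\prec z$ for all tame $Q$. One direction is Hölder's inequality. For the other, condition on $\{\pm Z>N^\kappa z\}$. Note also that $Z\prec z$ implies $Q(Z^2)\prec z^2$ for tame $Q$.

For a nonnegative increasing sequence $(z_n)_{n\ge0}$ put
$$\langle z\rangle_R=(1-e^{-1/R})\sum_ne^{-n/R}z_n,\qquad z^+_n=z_{n+1}-z_n.$$
Then $z_R\le e\langle z\rangle_R$ and $\langle z^+\rangle_R\le2R^{-1}\langle z\rangle_R$, and $\langle z\rangle_R$ increases with $R$. Given $X$, write $H_n=H_{X^n}$, $I_n=I_{X^n}$ and $E_n=\sum_{b\text{ in }X^n}Q(u_b^2)$.

**Lemma 3.1.** *For $R$ large, with constants independent of $X$,*
$$\frac d{dr}\langle H\rangle_R\le-c\langle I\rangle_R+CR^{-2}\langle H\rangle_R+C\langle E\rangle_R .$$

*Proof.* Write $F_n=F_{X^n}$. In (3.2), the bonds in $X^n$ contribute at most $-cI_n+CE_n$.

The other contributing bonds join $X^n$ to a site $y\in X^{n+1}\setminus X^n$. For these we may replace $F$ by $F_{n+1}$. Integration by parts in $\eta_y$ gives
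$$\partial_b\log F_n=Q(\partial_b\log F_{n+1}\,|\,X^n)\pm Q(V'(\eta_y)-\lambda_y\,|\,X^n),$$
where we condition on the spins in $X^n$.

By Jensen's inequality, the sum of $Q[(\partial_b\log F_{n+1})^2]$ over these bonds is at most $I_n^+$. The variables $V'(\eta_y)-\lambda_y$ are independent, centred and sub-Gaussian under $\mu$. By the conditional entropy inequality, the second moments of the last term therefore sum to at most $CH_n^+$.

Altogether these bonds contribute at most
$$C\sqrt{(I_n^++E_n^+)(I_n^++H_n^+)}\le\kappa R\,(I_n^++E_n^+)+\frac{C^2}{\kappa R}(I_n^++H_n^+).$$
Average over $n$ and choose $\kappa$ small. ∎

Put $\gamma=1/(4d+8)$. For a tiling of mesh $\ell$, choose functions $\theta_B$ supported in the blocks, with
$$0\le\theta_B\le\ell^{-d/2},\qquad|\Delta\theta_B|\le C\ell^{-d/2-2},\qquad\sum\theta_B\ge c\ell^{d/2}.$$

**Lemma 3.2.** *There are $\alpha_0,C_0>0$ with the following property for every fixed $K$. Let $|X|\le K$, $R_0\le R\le N^{1-\gamma}$, $\ell=\alpha_0R$, and let $Q$ be tame. Then*
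$$H_R(r)+\int_{r-R^2}^rI_R\le C_0\Big(\mathsf e+\sup_s\Sigma(s)+KR^{d+2}N^{-2}\Big),$$
*where $\Sigma=\langle\Sigma_n\rangle_R$ and $\Sigma_n=\sum_{B\subset X^{n+4\ell}}\big(1+Q[Y(\theta_B)^2]\big)$.*

*Proof.* We first show that, for $n\le N^{1-\gamma/2}$,
$$H_n\le C\ell^2I_{n+4\ell}+C\Sigma_n,\tag{3.4}$$
with $C$ independent of $K$ and $\alpha_0$.

Some layer of blocks orthogonal to $e_1$ misses $X^n$. List the blocks meeting $X^n$ as $B_1,B_2,\dots$, by decreasing distance from this layer. Let $B'_j$ be the neighbour of $B_j$ towards the layer. It is not among $B_1,\dots,B_j$.

Let $\mathcal G_j$ be generated by the spins in $B_1,\dots,B_j$, and let $p_x=\partial_x\log F_{n+4\ell}$. The chain rule for entropy and the logarithmic Sobolev inequality give
$$H_n\le C\sum_j\sum_{x\in B_j}Q\big[Q(p_x|\mathcal G_j)^2\big].$$

Let $k$ be the probability weight proportional to $\theta_{B_j'}$. With $\zeta_y$ from Lemma 2.1, put
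$$\bar\zeta=\sum k_y\zeta_y,\qquad\bar p=\sum k_y\zeta_yp_y/\bar\zeta.$$
Then $\sum_{x\in B_j}(p_x-\bar p)^2\le C\ell^2\sum_{b\subset B_j\cup B_j'}(\nabla_bp)^2$. On the other hand, integration by parts in the spins of $B_j'$ gives
$$Q(\bar p\,|\,\mathcal G_j)=Q\Big(\sum_yk_y(\eta_y-\rho_y)/\bar\zeta+O(\ell^{-d})\,\Big|\,\mathcal G_j\Big).$$
These two facts prove (3.4).

By (3.3), larger values of $n$ contribute negligibly to $\langle H\rangle_R$. Hence $\langle H\rangle_R\le C\ell^2\langle I\rangle_R+C\Sigma$. For $\alpha_0$ small, Lemma 3.1 now gives
$$\frac d{dr}\langle H\rangle_R\le-\frac c2\langle I\rangle_R-R^{-2}\langle H\rangle_R+CR^{-2}\Sigma+CKR^dN^{-2}+CQ|v|^2 .$$
Integrate from $-\infty$. ∎

### 3.2. From the macroscopic scale to the scale $N^\varepsilon$

**Lemma 3.3.** $\mathcal M\prec N^{d+3/2}$.

*Proof.* Let $Q$ be tame. Tile $\Lambda$ with mesh $\ell=\sqrt N$, and let $\eta_B,\rho_B,h_B$ be the block averages of $\eta_x,\rho_x,h(\eta_x)$. Let $L_B$ be the part of $L$ carried by the inner bonds of $B$. Let $\mathcal M_B$ be the squared $H^{-1}$ norm of $\eta-\eta_B$ for the Neumann Laplacian on $B$.

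There is an identity like (3.1) for $L_B\mathcal M_B$, with the effective resistances of $B$. These are at least $c_b$, by Rayleigh's principle. Therefore
$$L\mathcal M\le\sum_BL_B\mathcal M_B-2\sum_B|B|(\eta_B-\rho_B)(h_B-\tilde h(\rho_B))+\frac{CN^d}\ell+\frac{C\ell}N\sum_x(1+|\eta_x|).$$

Put $\bar I=I_\Lambda+N^{d-2}$. We have $\sum_b(\partial_b\mathcal M_B)^2=4\mathcal M_B\le C\ell^2\sum_{x\in B}\eta_x^2$. So integration by parts gives
$$\sum_BQ(L_B\mathcal M_B)\le C\ell N^{d/2}\bar I^{1/2}.$$

The canonical measures in (1.5) satisfy a logarithmic Sobolev inequality, uniformly in the size and the mean spin [MO]. The canonical mean of $h_B$ is $\tilde h(\eta_B)+O(|B|^{-1/2})$, uniformly in $\eta_B$ [C, Remark 3.3]. The entropy inequality then gives
$$\sum_B|B|\,Q\big[(h_B-\tilde h(\eta_B))^2\big]\le C(N^d\ell^{-d}+\ell^2\bar I).$$

Finally, $\tilde h'\ge c$, and
$$\mathcal M\le CN^2\sum_B|B|(\eta_B-\rho_B)^2+C\ell^2\sum_x(1+\eta_x^2).$$
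The extra drift under $Q$ contributes at most $C|v|\mathcal M^{1/2}$. Collecting these bounds,
$$\frac d{dr}Q(\mathcal M)\le-cN^{-2}Q(\mathcal M)+CN^{d-1/2}+CN^{3/2}I_\Lambda+CN^2Q|v|^2 .$$
By (3.3), $Q(\mathcal M)\le CN^{d+3/2}$. ∎

**Theorem 3.4.** *Let $R_0\le R\le N^{8\varepsilon}$.*

*(a) For all $R$-weights $\omega$ and all $x$, each of $Y(\omega)$, $w^f(\omega)$, $\hat a(\omega)$ and $\eta_x$ is $\prec1$.*

*(b) There is $C_1$ such that, for every fixed $K$ and $\beta$ and all large $N$, the following holds. If $|X|\le K$ and the event $\mathcal B$ depends only on the spins in $X^R$, then $\mu(\mathcal B)\le N^{-C_1\beta}$ implies $\pi(\mathcal B)\le N^{-\beta}$.*

It will be essential that $C_1$ does not depend on $K$.

*Proof.* For the moment let $R_0\le R\le N^{1-\gamma}$, and put $\delta_R=R^{-d/2}+R/N$. Say that $(R,\delta)$ *holds* if $Y(\theta)\prec R^{d/2}\delta$ for all $R$-bumps.

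Assume that $(R,\delta)$ holds with $\delta\ge\delta_R$. For tame $Q$ and $X=\{x\}$, Lemma 3.2 gives
$$H_R(r)+\int_{r-R^2}^rI_R\prec R^d\delta^2.\tag{3.5}$$
Consequently $Y(\omega)\prec R^{d/2}\delta$ for all $R$-weights. Moreover, by Lemma 2.3, for $R$-weights $\omega_r$ with a common centre,
$$R^{-2}\int_{s-R^2}^sw(\omega_r)(\eta(r))\,dr\prec R^{d/2}\delta\,(R^{-1/4}+\delta).$$

Let $s_0\to-\infty$ in (2.2), and write the result as $Y(\theta)=\mathsf M(\theta)+\mathcal E(\theta)$, where $\mathsf M$ is the stochastic integral. By (2.1),
$$\mathbb E\,e^{\mathsf M(\theta)}\le e^{C\|\theta\|_2^2}\quad\text{for every }\theta.\tag{3.6}$$
In $\mathcal E(\theta)$, cut $\Delta G$ and divide time into intervals of length $R^2$. By Lemma 2.2 the coefficients sum to $O(\log N)$. So for $R$-bumps
$$\mathcal E(\theta)\prec R^{d/2}\delta\,(R^{-1/4}+\delta).\tag{3.7}$$
Thus $(R,\delta_R+\delta(R^{-1/4}+\delta))$ holds. If $\delta$ is at most a negative power of $N$, finitely many repetitions give $(R,\delta_R)$.

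To start the induction, note that $|Y(\theta)|\le CR^{-1}\mathcal M^{1/2}$. By Lemma 3.3, $(N^{1-\gamma},N^{-1/8})$ holds.

To change scale, note that for $R'<R$ an $R'$-bump is $(R/R')^{d/2}$ times an $R$-weight. So $(R,\delta_R)$ implies $(R',(R/R')^d\delta_R)$. The last number is at most a negative power of $N$ if $R/R'$ is at most a small fixed power of $N$. In finitely many steps we obtain $(R,\delta_R)$ for all $R$ in the range.

For $R\le N^{8\varepsilon}$ we have $\delta_R\le2R^{-d/2}$. Then (3.5) reads $H_R\prec1$, and the entropy inequality gives (a). Also (3.7) reads $\mathcal E(\theta)\prec R^{-1/4}$.

For (b), consider any $m$ blocks. By (3.6) and Gaussian linearization, $\mathbb E\exp(c\sum_B\mathsf M(\theta_B)^2)\le2^m$. For tame $Q$ it follows that $\sum_BQ[Y(\theta_B)^2]\le C(\mathsf e+m)$, with $C$ independent of $m$. Lemma 3.2 therefore gives
$$H_R\le C\mathsf e+C_K,$$
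with $C$ independent of $K$. If $\pi(\mathcal B)>N^{-\beta}$, apply this to $Q=P(\cdot\,|\,\eta(0)\in\mathcal B)$ and use $H_R(0)\ge-\log\mu(\mathcal B)$. ∎

## 4. The localized process

Let $|X|\le K$ and $X^{R_*}\subset W\subset X^{2R_*}$. The *localized process* on $\mathbb R^W$ uses only the bonds in $W$. Denote its semigroup by $\bar P_r$.

It is reversible for a product measure $\bar\mu$ whose density is constant on each connected component of $W$. We take this constant to be $\rho_\pm$ if the component touches a reservoir, and one of the values $\rho_x$ on the component otherwise. It differs from $\rho_x$ by $O(R_*/N)$ there. In particular $\|d\mu/d\bar\mu\|_{L^2(\bar\mu)}\le2$ on $W$.

**Finite speed of propagation.** Start the localized process $\tilde\eta$ from $\eta_W(s_0)$, with the same Brownian motions as $\eta$. The coefficients are Lipschitz. So for even $p$, Itô's formula shows that
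$$\mathcal D(r)=\sum_{x\in W}e^{-\mathrm{dist}(x,X)}\,\mathbb E(\eta_x-\tilde\eta_x)^p$$
satisfies $\mathcal D'\le C\mathcal D+N^Ce^{-R_*}$. Hence
$$\|\eta_x(r)-\tilde\eta_x(r)\|_p\text{ is negligible for }x\in X^{N^{4\varepsilon}},\quad 0\le r-s_0\le2\tau.\tag{4.1}$$

**Local norms.** In Sections 4.1 and 4.2, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\bar\mu)$, and $g_U$ is the conditional expectation of $g$ given the spins in $U$. For $g(r)=\bar P_rg$ we now put
$$H_n=\|g(r)_{X^n}\|^2,\qquad I_n=\sum_{b\text{ in }X^n}\|\partial_b\,g(r)_{X^n}\|^2,$$
all sets being intersected with $W$. We have $\frac d{dr}H_n=-2\sum_b(a_b\partial_bg(r),\partial_bg(r)_{X^n})$. The proof of Lemma 3.1 applies, with Bessel's inequality in place of the entropy inequality. It gives, with constants independent of $X$,
$$\frac d{dr}\langle H\rangle_R\le-c\langle I\rangle_R+CR^{-2}\langle H\rangle_R.\tag{4.2}$$
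Fix a final time $s$ and define
$$\mathcal N(R)^2=\sup_{s-R^2\le r\le s}\langle H\rangle_R(r).$$
By (4.2),
$$\int_{s-R^2}^s\langle I\rangle_R\,dr\le C\mathcal N(R)^2,\qquad\mathcal N(R)^2\le CR^{-2}\int_{s-2R^2}^s\langle H\rangle_R\,dr.\tag{4.3}$$

### 4.1. Control by finitely many moments

A *monomial of scale $R$* is a product $Z=\prod_{i=1}^kY(\theta_i)$ with $0\le k\le K$, where the $\theta_i$ are $R$-bumps. Its centres are those of the $\theta_i$.

**Theorem 4.1.** *For every $M\geq1$ there are integers $A,K$ with the following property. Let $|X|\le K$ and $R_j=A^jR$, with $N^{\varepsilon/2}\le R\le R_J\le N^{3\varepsilon}$, and let $s\ge R_J^2$. There are families $\mathcal Z_j$ of boundedly many monomials of scale $R_j$, with centres in $X^{R_{j+1}}$, such that for every $g\in L^2(\bar\mu)$*
$$\mathcal N(R)\le C\sum_{j<J}A^{-Mj}m_j+CA^{-MJ}\|g\|,\qquad m_j^2=R_j^{-2}\int_{s-2R_j^2}^s\sum_{Z\in\mathcal Z_j}(g(r),Z)^2dr .$$

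*Proof.* Let $A\geq20$ be a multiple of $10$, let $0<\alpha\le1/A$, and put $K=\lceil\alpha^{-2}\rceil$. Given $R$, put $R'=AR/10$. Call $R$ *regular* if no distance between two points of $X$ lies in $(R',100R']$.

In this proof $C$ is independent of $A,\alpha,K$, while $C'$ may depend on them. We first show that, for regular $R$ and at any fixed time,
$$H_{R'}\le C\alpha^2\mathcal A+C'\sum_{Z\in\mathcal Z}(g,Z)^2,\qquad\mathcal A=R'^2I_{AR}+H_{AR},\tag{4.4}$$
for a bounded family $\mathcal Z$ of monomials of scale $R$. We may assume that $g$ depends only on the spins in $X^{AR}$.

*Step 1: derivatives of the marginal.* Tile $\Lambda$ with mesh $\ell=\alpha R'$, and let $U$ be the union of the blocks meeting $X^{R'}$. By regularity, $U$ splits into pieces of diameter at most $4R'$, at mutual distance at least $90R'$.

Translate each piece by $5R'$ in the direction $\pm e_1$, away from the nearer reservoir. This defines an injection $x\mapsto x'$ from $U$ into $X^{AR}\setminus U$. If $\bar\lambda$ is the chemical potential of $\bar\mu$, then
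$$\partial_xg_U=(\partial_xg-\partial_{x'}g)_U+\big(g\,(V'(\eta_{x'})-\bar\lambda)\big)_U .$$
Telescope the first term along the segment from $x$ to $x'$, and apply Bessel's inequality to the second. We obtain
$$\sum_{x\in U}\|\partial_xg_U\|^2\le C\mathcal A.\tag{4.5}$$

*Step 2: projection on the block sums.* Let $y_B$ be $|B|^{-1/2}\sum_{x\in B}\eta_x$, centred under $\bar\mu$. Let $\Gamma(y)$ be the conditional expectation of $g_U$ given all the $y_B$. By (1.5) and tensorization,
$$\|g_U-\Gamma\|^2\le C\ell^2I_{AR}\le C\alpha^2\mathcal A.\tag{4.6}$$

The derivative in $y_B$ of the canonical mean $\nu(g_U)$ on $B$ equals
$$\nu\Big(|B|^{-1/2}\sum_{x\in B}\partial_xg_U\Big)-\mathrm{Cov}_\nu\Big(g_U,\,|B|^{-1/2}\sum_{x\in B}V'(\eta_x)\Big).$$
Apply the first inequality in (1.5) to both arguments of the covariance. The square of this derivative is then at most $C\sum_{x\in B}\nu[(\partial_xg_U)^2]$. By (4.5),
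$$\sum_B\|\partial\Gamma/\partial y_B\|^2\le C\mathcal A.\tag{4.7}$$

*Step 3: polynomial approximation.* Write $y_B=T_B(z_B)$, with $T_B$ increasing and $z_B$ standard Gaussian. We claim that $T_B'\le C$.

Let $q$ be the density of $y_B$. By Lemma 2.1 it satisfies $(\kappa q)'=-yq$, where $\kappa(y)\in[c,C]$ is the conditional mean of $|B|^{-1}\sum_x\zeta_x$. For $y\ge0$ its tail $\bar q$ therefore satisfies
$$ce^{-Cy^2}\le\bar q(y)\le Cq(y)/(1+y).$$
The Gaussian isoperimetric function at $\bar q$ is at most $C\bar q\sqrt{\log(e/\bar q)}\le Cq$, and its ratio to $q$ is $T_B'$. The case $y\le0$ is symmetric. This proves the claim.

By (4.7), $\Gamma$ has Gaussian Dirichlet form at most $C\mathcal A$ as a function of $z$. Expanding it in the orthonormal Hermite polynomials $\mathsf H_{\mathbf k}$ gives
$$\|\Gamma\|^2\le\frac CK\mathcal A+\sum_{|\mathbf k|\le K}(g,\mathsf H_{\mathbf k}(z))^2.$$
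The number of terms in the sum is at most $C'$.

By the central limit theorem, $z_B-y_B/\|y_B\|\to0$ in every $L^p$. Smoothing the indicator of $B$ near its boundary approximates $y_B$ in $L^p$, to any fixed accuracy, by a bounded multiple of $Y(\theta)$ with $\theta$ an $R$-bump. The discrepancy between the two centrings is $O(R^{d/2}R_*/N)=o(1)$.

The last sum is thus at most $\alpha^2H_{AR}+C'\sum_{\mathcal Z}(g,Z)^2$. Together with (4.6), this proves (4.4).

*Step 4: iteration.* Comparing the exponential weights gives
$$\langle H\rangle_R\le H_{R'}+CAe^{-A/20}\langle H\rangle_{AR}.$$
With (4.3) and (4.4) we obtain, for regular $R_j$,
$$\mathcal N(R_j)^2\le C\big(Ae^{-A/20}+\alpha^2A^2\big)\,\mathcal N(R_{j+1})^2+C'm_j^2 .$$
Choose $A$, and then $\alpha$, so that the first coefficient is at most $A^{-2M}$.

At most $K^2$ of the scales $R_j$ are not regular. For these we use $\mathcal N(R_j)\le\mathcal N(R_{j+1})$, which changes only the constant. Finally, $\mathcal N(R_J)\le\|g\|$. ∎

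From now on constants may depend on $M$, $A$ and $K$.

### 4.2. Small observables

A *cell* of scale $R$, with final time $s$ and centres $x_1,\dots,x_k$, where $k\le K$, is a random variable
$$\mathcal W=R^{-2}\int_{s-R^2}^s\Psi_r(\eta(r))\,dr,\qquad\Psi_r=\Xi_r\prod_{i=2}^kY(\omega_{i,r}).$$
Here $\omega_{i,r}$ is a deterministic $R$-weight centred at $x_i$. The factor $\Xi_r$ is either $w(\omega_{1,r})$ or $R^{-d/2}\hat a(\omega_{1,r})$.

**Lemma 4.2.** *(a) Let $X$ be the set of centres of a cell of scale $R\in[R_0,N^{2\varepsilon}]$. Then*
$$R^{-2}\int_{s-R^2}^s|(g(r),\Psi_r)|\,dr\le CR^{-1/4}\mathcal N(R).$$

*(b) Let $M\ge d(2d+1)$ and $X=\{x\}$, with $x$ at distance at least $N^{8\varepsilon}$ from the reservoirs. For a suitable cube $W$, with $\bar\mu$ of density $\rho_x$, and for $s=\tau$,*
$$|(g(s),w_x^f)|\le CR_0^{-d/2-1/8}\,\mathcal N(R_0\log^2N)+\text{negligible}\cdot\|g\|.$$

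*Proof.* (a) If $\Xi=R^{-d/2}\hat a(\omega)$, then $\|\Psi\|\le CR^{-d/2}$, which suffices.

Otherwise replace $w$ by its analogue for the profile of $\bar\mu$. This costs $O(R^{d/2}R_*/N)$ in every $L^p$. Apply Lemma 2.3 to $F=g(r)_{X^R}\prod_{i\geq2}Y(\omega_i)$. The derivative falls either on $g$ or on a factor $Y(\omega_i)$, so
$$|(g(r),\Psi)|\le CR^{3/4}I_R^{1/2}+CR^{-1/4}H_R^{1/2}.\tag{4.8}$$
Now use (4.3).

(b) Take first a cube of radius $3R_*/2$ centred at $x$, and centre all the $w_y^f$ at the density $\rho_x$. Put $R=R_0^{1-1/(4d+2)}$. For $y\in\{x\}^R$ let
$$u_y=R^{-2}\int_{R_0^2-R^2}^{R_0^2}\bar P_rw_y^f\,dr.$$
In the absence of further factors, (4.8) holds for $w^f(\omega)$ whenever $\|\omega\|_2\le1$. With final time $R_0^2$, it follows that
$$\sum_y(g,u_y)^2\le CR^{-1/2}\mathcal N(R)^2 .$$

Apply Theorem 4.1 with the largest $J$ such that $R_J\le R_0$. Then sum over an orthonormal basis $g$ of the span of the $u_y$. By Bessel's inequality the sum of $m_j^2$ over this basis is bounded. The remainder contributes $CR^dA^{-2MJ}\le C$. Thus
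$$\sum_y\|u_y\|^2\le CR^{-1/2}.$$
By the spectral theorem, some $y$ then satisfies
$$\|\bar P_{R_0^2}w^f_y\|\le\|u_y\|\le CR^{-d/2-1/4}=CR_0^{-d/2-1/8}.$$
The localized process is translation covariant. So we may shift the cube in such a way that this site becomes $x$.

Let $u=\bar P_{R_0^2}w_x^f$ and $n=R_0\log^2N$. If $g_{X^n}=0$, then (4.2) at scale $R_0$ gives $|(g,u)|\le Ce^{-n/2R_0}\|g\|$. Hence $\|u-u_{X^n}\|$ is negligible. Since $(g(s),w^f_x)=(g(s-R_0^2),u)$, the claim follows. ∎

### 4.3. Return to the steady state

**Lemma 4.3.** *Given $\beta$, the following holds if $M$ is large enough. Let $\mathcal W$ be one of the following.*

- *A cell of scale $R\in[R_0,N^{2\varepsilon}]$ with final time $s$ and set of centres $X$. Put $\varkappa=R^{-1/4}$.*
- *The variable $w_x^f(\eta(s))$, with $x$ as in Lemma 4.2(b). Put $X=\{x\}$, $R=R_0\log^2N$ and $\varkappa=R_0^{-d/2-1/8}$.*

*Let $J$ be maximal with $R_J\le N^{3\varepsilon}$. If $\Phi$ is $\mathcal F_{s-\tau}$-measurable and $\|\Phi\|_2\le1$, then*
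$$|\mathbb E\,\Phi\mathcal W|\le C\varkappa\sum_{j<J}A^{-Mj}\sup\big|\mathbb E\,\Phi Z(\eta(r))\big|+N^{-\beta}.$$
*The supremum is over $r\in[s-2R_j^2,s]$ and over the monomials of scale $R_j$ with centres in $X^{R_{j+1}}$.*

*Proof.* Start the localized process at time $s-\tau$. For a path functional $\mathcal O$, let $\bar{\mathcal O}$ be its expectation under this process, as a function of the starting point. Lemma 4.2 and Theorem 4.1 give
$$|(g,\bar{\mathcal W})|\le C\varkappa\sum_jA^{-Mj}m_j+CN^{-M\varepsilon}\|g\|\qquad\text{for all }g.$$
By the Hahn–Banach theorem there is a functional
$$\Theta=\sum_{j<J}R_j^{-2}\int_{s-2R_j^2}^s\sum_{Z\in\mathcal Z_j}c_{j,Z}(r)Z(\eta(r))\,dr,\qquad R_j^{-2}\!\int\sum_Zc_{j,Z}^2\,dr\le C\varkappa^2A^{-2Mj},$$
such that $k=\bar{\mathcal W}-\bar\Theta$ satisfies $\|k\|_{L^2(\bar\mu)}\le CN^{-M\varepsilon}$.

By (4.1), $\mathbb E\,\Phi(\mathcal W-\Theta)$ equals $\mathbb E\,\Phi\,k(\eta(s-\tau))$ up to a negligible error. By (4.1) and Theorem 3.4(a), $\|k\|_{L^4(\pi)}\prec1$.

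The event $\mathcal B=\{|k|>N^{-\beta-1}\}$ satisfies
$$\mu(\mathcal B)\le2\bar\mu(\mathcal B)^{1/2}\le CN^{\beta+1-M\varepsilon}.$$
The constant $C_1$ of Theorem 3.4(b) does not depend on $K$, and hence not on $M$. So for $M$ large we have $\pi(\mathcal B)\le N^{-4\beta-8}$. Therefore $\|k\|_{L^2(\pi)}\le2N^{-\beta-1}$. ∎

## 5. Proof of Theorem 1.1

### 5.1. Response to a perturbation

Put $T=N^{2d+5}$ and $S_*=R_*^{d+4}\le N^{1/2}$. A *source* is a random variable $\Phi$ with $\|\Phi\|_2\le1$, of one of two kinds.

- A *local* source is a stochastic integral $\Phi=\int_0^1v\,dB_b$ over one bond. We then let $z\in\Lambda$ be an end of $b$, and put $\Gamma_\Phi=1$.
- An *initial* source is $\mathcal F_0$-measurable and centred. We then let $z$ be any site, and put $\Gamma_\Phi=N^{d+4}$.

For $0\le s\le T$ and $t=\tau+s$ define
$$\mathfrak q_s(x)=\Gamma_\Phi\,t^{-1/2}\big(1+S_*t^{-1/2}\big)\,\mathfrak p_t(x-z).$$
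The following properties are read off from the definition. In (ii) and (v), $1\le R^2\le\tau$.

1. (i) $\mathfrak q$ changes by a bounded factor when $x$ moves by $\sqrt\tau$ or $s$ moves by $\tau$.
2. (ii) $\int_0^s(R^2+t)^{-1}\,\mathfrak p_{R^2+t}*\mathfrak q_{s-t}\,dt\le C\log N\;\mathfrak q_s$.
3. (iii) $\mathfrak q\ge N^{1-\beta}$ for some $\beta=\beta(d)$.
4. (iv) For a local source, $\mathfrak q_s(x)\ge cR_*$ if $s\le2\tau$ and $|x-z|\le2R_*$. For an initial source, $Ne^{-c's/N^2}\le C_{c'}\,\mathfrak q_s(x)$ for every $c'>0$.
5. (v) $\bar t^{-1/2}\mathfrak p_{\bar t}(x-z)\le C\mathfrak q_s(x)$ for $\bar t=R^2+s-r$ and $0\le r\le\min(1,s)$.

Fix $M$ as required by Lemmas 4.2 and 4.3 for this $\beta$, and also so that $(M-1)\varepsilon\ge\beta$. This fixes $A$ and $K$. In the cells below, the weights vanish at negative times.

**Theorem 5.1.** *For every source and $0\le s\le T$, a cell of scale $R_0$ with final time $s$ and centres $x_i$ satisfies*
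$$|\mathbb E\,\Phi\mathcal W|\prec R_0^{d/2-1/4}\sum_i\mathfrak q_s(x_i).\tag{5.1}$$
*If $x$ is at distance at least $N^{8\varepsilon}$ from the reservoirs, then*
$$|\mathbb E\,\Phi\,w^f_x(\eta(s))|\prec R_0^{-1/8}\,\mathfrak q_s(x).\tag{5.2}$$

*Proof.* Put $e(R)=R_0^{d/2}(R/R_0)^{M-1}$. Let $\mathcal V$ be the smallest constant such that
$$|\mathbb E\,\Phi Z(\eta(s))|\le\mathcal V\,e(R)\sum_i\mathfrak q_s(x_i)$$
for all $s\in[0,T]$ and all monomials of scale $R\in[R_0,N^{3\varepsilon}]$, with centres $x_i$. It is finite, by (iii) and Theorem 3.4(a). By the choice of $M$, the scales $R>N^{2\varepsilon}$ contribute $\prec1$ to $\mathcal V$. Let now $R\le N^{2\varepsilon}$.

*Cells in terms of monomials.* We claim that every cell of scale $R$ satisfies
$$|\mathbb E\,\Phi\mathcal W|\prec(1+\mathcal V)R^{-1/4}e(R)\sum_i\mathfrak q_s(x_i).\tag{5.3}$$
For $s\ge\tau+1$ this follows from Lemma 4.3, (i) and (iii).

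Let $s<\tau+1$. If the source is initial, or if it is local with $z\in X^{2R_*}$, use $\mathcal W\prec1$ and (iv).

In the remaining case, replace $\eta$ by the localized process started at time $0$, using (4.1). That process is a function of $\eta(0)$ and of Brownian motions other than $B_b$. Its functionals are therefore orthogonal to $\Phi$. This proves (5.3).

*Monomials in terms of cells.* Let $Z=\prod_iY(\theta_i)$, and let $G_{i,t}$ be the evolution of $\theta_i$. Let $\mathsf g_t$ be an auxiliary centred Gaussian vector with covariance
$$2\int_0^t\sum_b\chi_b\nabla_bG_{i,t'}\nabla_bG_{j,t'}\,dt'.$$
This covariance is bounded, by (2.1). Averaging over $\mathsf g_t$ only, define
$$F_t=\mathbf E\prod_i\big(Y(G_{i,t})+\mathsf g_{i,t}\big).$$
Let $F_t^i$ and $F^{ij}_t$ be the same expression with the indicated factors omitted. Then $F_0=Z$, and
$$(L-\partial_t)F_t=\sum_iw(\Delta G_{i,t})F_t^i+\sum_{i\ne j}\hat a(\nabla G_{i,t}\nabla G_{j,t})F_t^{ij}.\tag{5.4}$$
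Cutting $G_{i,t}$ and using Theorem 3.4(a) gives $Y(G_{i,t})\prec e^{-ct/N^2}$.

Apply Itô's formula to $F_{s-r}(\eta(r))$ on $[0,s]$, multiply by $\Phi$ and take expectations. There is an initial term, a martingale term, and the integral of (5.4).

For an initial source the martingale term vanishes. The initial term is $\prec e^{-cs/N^2}$, which is controlled by (iv).

For a local source the initial term vanishes. The martingale term is
$$\mathbb E\int_0^{1\wedge s}v\sqrt{2a_b}\sum_i\nabla_bG_{i,s-r}\,F^i_{s-r}\,dr\prec R^{d/2}\sum_i\mathfrak q_s(x_i),$$
by Lemma 2.2 and (v).

Consider the integral of (5.4). The factors $F^i,F^{ij}$ are combinations, with bounded coefficients, of products of the remaining $Y(G_l)$. With $\bar t=R^2+t$, Lemma 2.2 gives
$$|\Delta G_i|\le C\bar t^{-1}R^{d/2}\mathfrak p_{\bar t}(\cdot-x_i),\qquad|\nabla G_i\nabla G_j|\le C\bar t^{-1}\mathfrak p_{\bar t}(\cdot-x_i).$$
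Cut every factor, and divide time into intervals of length $R^2$. The integral becomes a sum of cells. A cell at time $s-t$ with centres $y_l$ has coefficient at most
$$CR^2\,\bar t^{-1}\prod_lR^d\mathfrak p_{\bar t}(y_l-x_l).$$
Insert (5.3). In the term containing $\mathfrak q(y_l)$, the sums over the other centres are bounded. The sum over $y_l$ and over time is estimated by (i) and (ii).

Since $R^{d/2}\le e(R)$, we conclude that
$$\mathcal V\prec1+R_0^{-1/4}\mathcal V.$$
Hence $\mathcal V\prec1$, and (5.3) becomes (5.1).

For $s\ge\tau+1$, (5.2) now follows from the second case of Lemma 4.3. For $s<\tau+1$ it follows as in the proof of (5.3). ∎

### 5.2. The covariance

Let $x=x_N$ and $y=y_N$. Both points are at distance at least $cN$ from the reservoirs and from each other. Let $G^x_t$ be the evolution of $1_x$, and put
$$\mathsf M_x=\sum_b\int_0^T\sqrt{2a_b}\,\nabla_bG^x_{T-r}\,dB_b .$$
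By (2.2),
$$f(\eta_x(T))=\tilde f(\rho_x)+\tilde f'(\rho_x)\mathsf M_x+\mathcal R_x,$$
where
$$\mathcal R_x=w_x^f(\eta(T))+\tilde f'(\rho_x)\Big[Y(G^x_T)(\eta(0))+\int_0^Tw(\Delta G^x_{T-r})(\eta(r))\,dr\Big].$$
The term $Y(G_T^x)$ is negligible.

By martingale representation, the centred variables in $L^2(\mathcal F_T)$ form an orthogonal sum of subspaces. One summand consists of the initial sources. The others, indexed by $(b,n)$, consist of the stochastic integrals against $B_b$ over $[n,n+1]$. By stationarity, Theorem 5.1 applies to each of these with $s=T-n$.

The component of $\mathsf M_x$ in the summand $(b,n)$ has norm at most $C\mathfrak q_s(x)$, by (v).

To estimate the component of $\mathcal R_x$, use (5.2) at the sites at distance at least $N^{8\varepsilon}$ from the reservoirs. The other sites are at distance at least $cN$ from $x$. There Lemma 2.2 gives
$$|\Delta G^x_t|\le C(R_0^2+t)^{-1}\mathfrak p_{R_0^2+t}(\cdot-x),$$
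so we may cut and use (5.1). By (ii), the component of $\mathcal R_x$ has norm $\prec R_0^{-1/8}\mathfrak q_s(x)$.

In the same way, the initial component of $\mathcal R_x$ has norm $\prec N^{d+4}/T=N^{-d-1}$. That of $\mathsf M_x$ is zero. Moreover,
$$\sum_{b,n}\mathfrak q_{T-n}(x)\,\mathfrak q_{T-n}(y)\le C\int_\tau^\infty t^{-1}\big(1+S_*^2/t\big)\,\mathfrak p_t(x-y)\,dt\le CN^{-d}.$$
It follows that
$$\mathrm{Cov}_\pi(f_1(\eta_x),f_2(\eta_y))-\tilde f_1'(\rho_x)\tilde f_2'(\rho_y)\,\mathbb E\,\mathsf M_x\mathsf M_y\prec R_0^{-1/8}N^{-d}.\tag{5.5}$$

It remains to compute
$$\mathbb E\,\mathsf M_x\mathsf M_y=2\int_0^T\sum_b\pi(a_b)\,\nabla_bG_t^x\,\nabla_bG_t^y\,dt.$$
Since $|x-y|\ge cN$, we have
$$|\nabla G_t^x\nabla G^y_t|\le C\bar t^{-1}\mathfrak p_{\bar t}(\cdot-x)\mathfrak p_{\bar t}(\cdot-y),\qquad\bar t=R_0^2+t.$$
Cut this product into $R_0$-weights and use $\hat a(\omega)\prec1$. This allows us to replace $\pi(a_b)$ by $\chi_b$, with an error $\prec R_0^{-d/2}N^{-d}$. We may also replace $T$ by $\infty$.

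For any two solutions $G,G'$ of the linearized equation, summation by parts and $\chi=D\sigma^2$ give
$$2\sum_b\chi_b\nabla_bG\,\nabla_bG'=\sum_z\Delta[\chi(\rho)](z)\,G(z)G'(z)-\partial_t\sum_z\sigma^2(\rho_z)\,G(z)G'(z).$$
Integrate in time. Since $x\ne y$, the last term disappears, and we are left with
$$\mathcal C_N(x,y)=\int_0^\infty\sum_z\Delta[\chi(\rho)](z)\,G_t^x(z)\,G_t^y(z)\,dt.\tag{5.6}$$
We have proved that
$$\mathrm{Cov}_\pi(f_1(\eta_x),f_2(\eta_y))=\tilde f_1'(\rho_x)\tilde f_2'(\rho_y)\,\mathcal C_N(x,y)+O(N^{-d-\varepsilon/9}).$$

By Lemma 2.2, the functions $N^dG^x_{N^2t}(Nz)$ are equicontinuous for $t$ away from $0$. Every limit solves the Dirichlet problem for $\partial_t=D(\bar\rho)\Delta$ with initial datum $\delta_u$, and so equals $\mathsf p_t(z,u)$. The same lemma gives dominated convergence in (5.6). Hence $N^d\mathcal C_N(x,y)\to\mathcal C(u,v)$, and Theorem 1.1 follows. ∎

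## 6. Stationary fluctuations

For $\vartheta\in C_c^\infty(\Omega)$ define the fluctuation field
$$\mathcal Y_N(\vartheta)=N^{-d/2}\sum_x\vartheta(x/N)\big(\eta_x-\pi_N(\eta_x)\big).$$

**Corollary 6.1.** *In every dimension, under $\pi_N$, the finite-dimensional distributions and the covariances of $\mathcal Y_N$ converge to those of the centred Gaussian field with variance*
$$\int_\Omega\sigma^2(\bar\rho)\,\vartheta^2\,du+\int_\Omega\int_\Omega\mathcal C(u,v)\,\vartheta(u)\vartheta(v)\,du\,dv .$$

*Proof.* By linearity it suffices to treat one test function. Apply (2.2) on $[0,T]$ to $\theta=N^{-d/2}\vartheta(\cdot/N)$, which is a bounded multiple of an $N$-bump. The first term is negligible, and
$$N|\nabla G_t|+N^2|\Delta G_t|\le CN^{-d/2}e^{-ct/N^2}.$$

Write the last term of (2.2) as a sum of cells of scale $R_0$. For a local source,
$$\sum_x\mathfrak q_s(x)\le Ct^{-1/2}(1+S_*t^{-1/2})(1+t/N^2)^{-d/2},\qquad t=\tau+s.$$
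By (5.1), the component of that term in the summand $(b,T-s)$ has norm
$$\prec R_0^{-1/4}N^{-d/2-2}\int_0^se^{-ct/N^2}\sum_x\mathfrak q_{s-t}(x)\,dt\le CR_0^{-1/4}N^{-d/2-1}(1+s/N^2)^{-1}.$$
The squares of these norms sum to $\prec R_0^{-1/2}$. The same estimate, multiplied by $N^{d+4}$ and taken at $s=T$, shows that the initial component tends to zero. So the variance of the last term of (2.2) tends to zero.

What remains is a continuous martingale with quadratic variation $2\int_0^T\sum_ba_b(\nabla_bG_t)^2dt$. By Theorem 3.4(a) we may replace $a_b$ by $\chi_b$ here, with an error $\prec R_0^{-d/2}$. By the identity preceding (5.6), the resulting number converges to the stated variance. The martingale central limit theorem completes the proof. ∎
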